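\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}\newcommand{\Zl}{\Z_{(\ell)}}
\newcommand{\hyp}{\mathfrak H}\newcommand{\p}{\mathfrak p}\newcommand{\PP}{\mathfrak P}
\newcommand{\q}{\mathfrak q}\newcommand{\m}{\mathfrak m}\newcommand{\dd}{\mathfrak d}
\newcommand{\n}{\mathfrak n}\newcommand{\cO}{\mathcal O}\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}\newcommand{\cD}{\mathcal D}\newcommand{\one}{\mathbf 1}
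\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\lk}{lk}\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\N}{N}\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Sel}{Sel}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[Linking numbers and transfer of torsion homology]
{Linking numbers and the Jacquet--Langlands transfer of torsion homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An Eichler order in a Kleinian quaternion division algebra over a number field $F$
gives rise to a closed hyperbolic $3$-orbifold. The Jacquet--Langlands
correspondence transfers its spectrum to $\PGL_2$, and Calegari and Venkatesh have
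conjectured that its torsion homology transfers too. The Cheeger--M\"uller Theorem
compares the orders of the groups involved, but does not see the Hecke operators.
Here, we transfer the Hecke eigenvalues. We prove that a mod $\ell$ eigenclass of
multiplicity one that is non-degenerate at one prime has a base change to $\PGL_2$
over infinitely many quadratic extensions of $F$. If $F$ is imaginary quadratic and
a suitable period of the class is non-zero, then the class transfers to $\PGL_2$
over $F$ itself, and so has a Galois representation. The class is not assumed to
lift to characteristic $0$. The proofs use linking numbers of closed geodesics in
place of analytic torsion.
\end{abstract}

\maketitle

\section{Introduction}\noindent
How much a relation between the spectra of two manifolds says about their torsion
homology depends on where the relation comes from. Bartel and Page \cite{BP1} showed
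that two manifolds obtained by Sunada's method from a finite group have the same
$\ell$-primary torsion whenever $\ell$ does not divide the order of the group. In
\cite{BP2} they treat the examples of Vign\'eras. In both cases the manifolds are
commensurable, so there are maps between their homology groups. Both papers point
to the Jacquet--Langlands correspondence as a related setting. There the manifolds
are not commensurable, and no such maps are available.

Let us recall that setting. Let $F$ be a number field with exactly one complex
place, let $D$ be a quaternion division algebra over $F$ of discriminant $\dd$ that
ramifies at all real places, and let $\cO\subset D$ be an Eichler order of level
$\n$. Let $G$ be the algebraic group $D^\times/F^\times$, let $\A_F$ be the ring of
\emph{finite} ad\`eles, and let $U\subset G(\A_F)$ be the image of
$\hat\cO^\times$. If $\hyp$ denotes hyperbolic $3$-space, then
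\[
Y=G(F)\backslash\bigl(\hyp\times G(\A_F)/U\bigr)
\]
is a closed oriented hyperbolic $3$-orbifold, possibly disconnected. For a totally
complex number field $E$ with $r$ infinite places and a compact open subgroup $U'$,
put
\[
X_E(U')=\PGL_2(E)\backslash\bigl(\hyp^r\times\PGL_2(\A_E)/U'\bigr).
\]

Fix a prime number $\ell$ with $[F(\zeta_\ell):F]>2$, for example any
$\ell>2[F:\Q]+1$, and let $k=\bar\F_\ell$. Let $\varphi\in H^1(Y,k)$ be a non-zero
class with $T_\p\varphi=a_\p\varphi$ for all $\p\nmid\dd\n$, where $T_\p$ is the
Hecke operator. Its \emph{base change} to a quadratic extension $K/F$ is the system
$(a_\PP)$ defined for $\PP\mid\p$ by $a_\PP=a_\p$ if $\p$ is split, and by
$a_\PP=a_\p^2-2\N\p$ if $\p$ is inert. We call a system of eigenvalues
\emph{automorphic over $E$} if it agrees at all but finitely many primes with that
of an eigenclass in $H^*(X_E(U'),k)$, for some $U'$.

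\begin{question}\label{q:main}
Do the eigenvalues of $\varphi$, or those of a base change of $\varphi$, occur in
the cohomology of $\PGL_2$?
\end{question}

If $\varphi$ lifts to characteristic $0$, then they do, by \cite{JL,Langlands}. In
general $\varphi$ comes from torsion in $H_1(Y,\Z)$, and has no automorphic form
attached to it. Calegari and Venkatesh conjecture that the correspondence holds all
the same \cite[Conjecture 2.2.8]{CV}. They prove numerical versions of this using
the Cheeger--M\"uller Theorem, and numerical versions of base change are proved in
\cite{Lipnowski,BL}. These results concern orders of torsion groups, and do not
identify any eigenvalues. Treumann and Venkatesh \cite{TV} transfer eigenvalues
along cyclic extensions whose degree is the characteristic of the coefficients, so
for quadratic extensions their method needs $\ell=2$. We know of no earlier
answer to Question \ref{q:main} for torsion classes in odd characteristic.

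\begin{definition}
The class $\varphi$ has \emph{multiplicity one} if every class in $H^1(Y,k)$ on
which $T_\p$ acts by $a_\p$ for all but finitely many $\p$ is a multiple of
$\varphi$. A prime $\q$ of $F$ is \emph{admissible} if its norm is a prime number
$q\geq5$ that is unramified in $F$ and coprime to $\dd\n$, if
$q\not\equiv0,-1\pmod\ell$, and if $a_\q\notin\{0,\pm(q+1)\}$.
\end{definition}

Multiplicity one is automatic if $H_1(Y,\F_\ell)$ has order $\ell$. An admissible
prime is found by computing a single eigenvalue. Our main result is the following.

\begin{theorem}\label{thm:main}
Suppose that $\varphi$ has multiplicity one and that there is an admissible prime.
Then for infinitely many totally complex quadratic extensions $K/F$, the base
change of $\varphi$ is automorphic over $K$.
\end{theorem}

A quadratic extension $K\subset D$ of $F$ and an element $g\in G(\A_F)$ determine
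closed geodesics $Z(sg)$ in $Y$, indexed by the elements $s$ of a class group $P_g$
of $K$ (see Section \ref{sec:cycles}). We collect the periods of $\varphi$ along
them in the element
\[
\theta_g=\sum_{s\in P_g}\varphi(Z(sg))\,[s]\in k[P_g].
\]
Theorem \ref{thm:main} is deduced from the first part of the following criterion.

\begin{theorem}\label{thm:criterion}
Suppose that $\varphi$ has multiplicity one, and let $\q$ be an admissible prime of
norm $q$. Let $K\subset D$ be a quadratic extension of $F$, not contained in
$F(\zeta_\ell)$, in which all primes of $F$ above $q$ are inert. Let $g\in G(\A_F)$.
\begin{enumerate}
\item If $\theta_g^2\neq0$, then the base change of $\varphi$ is automorphic over $K$.
\item Suppose that $F$ is imaginary quadratic, and that $\chi(\theta_g)\neq0$ for a
character of $P_g$ of the form $\chi=\nu\circ\N_{K/F}$, where $\nu$ is an id\`ele
class character of $F$ with $\nu^2=1$. Then $(a_\p)$ is automorphic over $F$.
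\end{enumerate}
\end{theorem}

Scholze \cite{Scholze} has attached Galois representations to torsion classes for
$\GL_n$ over CM fields. Theorem \ref{thm:criterion} carries them over to closed
$3$-orbifolds, with no condition on the ramification of $D$.

\begin{corollary}\label{cor:galois}
In case \textup{(2)} of Theorem \ref{thm:criterion}, there is a continuous
representation $\Gal(\bar F/F)\to\GL_2(k)$ under which the Frobenius element at $\p$
has characteristic polynomial $X^2-a_\p X+\N\p$ for all but finitely many $\p$. In
case \textup{(1)}, the same holds over $K$ for the base change if $K$ is a CM field.
\end{corollary}

We do not prove the full conjecture of Calegari and Venkatesh. We do not control
the level $U'$ or compare orders of localised homology groups, and we cannot
prescribe the field $K$ in Theorem \ref{thm:main}. The hypothesis on periods in
Theorem \ref{thm:criterion}(2) is a finite computation for given $K$ and $g$, but we
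do not prove that it can always be satisfied.

The idea of the proof is as follows. The linking number of two rationally trivial
closed geodesics is a rational number whose denominator detects torsion. Like
analytic torsion, it can be computed from the Laplace operator. Unlike analytic
torsion, it keeps its topological meaning when a Hecke operator is inserted. We
show that a class group average of such linking numbers in $Y$ is a linking number
of two totally geodesic cycles in $X_K(U')$, or in $X_F(U')$. If the eigenvalues
did not occur there, that number would be $\ell$-integral.

The matching of double cosets behind this identity is due to Jacquet
\cite{Jacquet1,Jacquet2}, who used it to reprove theorems of Waldspurger
\cite{Waldspurger}. We derive the local statements afresh, because we need them
with integral test functions. Linking numbers of geodesics in arithmetic
$3$-manifolds have also been studied, for a different purpose, by Christensen
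\cite{Christensen}. The auxiliary primes in our last step are chosen in the manner
of Taylor and Wiles \cite{TW}.

Section \ref{sec:cycles} sets up the cycles and produces non-integral linking
numbers. In Section \ref{sec:linking} we write linking numbers as sums over double
cosets, and in Section \ref{sec:orbital} we compare the terms of these sums.
Theorem \ref{thm:criterion} and Corollary \ref{cor:galois} are proved in Section
\ref{sec:transfer}. In Section \ref{sec:periods} we construct $K$ and $g$ with
$\theta_g^2\ne0$, which proves Theorem \ref{thm:main}.

Homology has coefficients in $\Zl$ unless stated otherwise. Every base field $E$
below satisfies $[E(\zeta_\ell):E]>2$, so $\ell\geq 5$, and $E$ has large primes of
norm $\not\equiv0,\pm1\pmod\ell$. Principal level at such a prime exhibits each of
our orbifolds as the quotient of a manifold by a group of order prime to $\ell$.
Poincar\'e duality, intersection numbers and linking forms therefore behave over
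$\Zl$ as they do for manifolds. Integrals are orbifold integrals. We regard $F$ as a
subfield of $\C$, and for $a$ in $K$ or its completions we write $\N a=a\bar a$ for
the relative norm.

\section{Hecke operators and geodesic cycles}\label{sec:cycles}
Until the end of Section \ref{sec:transfer}, let $\varphi$, $\q$ and $K$ be as in
Theorem \ref{thm:criterion}. Let $\eta$ be the quadratic character of $K/F$, and
let $S\subset G$ be the torus $K^\times/F^\times$. Write $D=K\oplus Kj$, where
$ja=\bar aj$ and $j^2=e\in F^\times$. The field $K$ is totally complex, and $e$ is
negative at all real places.

\begin{notation}
Let $(E,G',S')$ be either $(F,G,S)$, in which case we put $r=1$, or $(E,\PGL_2,A)$
with $E$ totally complex. Here $A$ is the diagonal torus, and we identify $s$ with
$\diag(s,1)$. We split $D$ at the complex place so that $K$ is diagonal. Let
$L\subset\hyp$ be the geodesic from $0$ to $\infty$. The oriented flat
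$\Lambda=L^r$ is preserved by $S'(E)$.
\end{notation}

\begin{definition}
A \emph{weight} is a function $z\colon G'(\A_E)/U'\to\Zl$ that is left invariant
under $S'(E)$ and supported on finitely many $S'(E)$-orbits. Given also a form
$\omega$ on $\hyp^r$ that is invariant under the diagonal torus and supported within
bounded distance of $\Lambda$, the locally finite sums
\[
Z[z]=\sum_{\gamma\in S'(E)\backslash G'(E)}z(\gamma g)\,\gamma^{-1}\Lambda,\qquad
\omega[z]=\sum_{\gamma\in S'(E)\backslash G'(E)}z(\gamma g)\,\gamma^*\omega
\]
on the components $\hyp^r\times\{gU'\}$ define a cycle and a form on the quotient by
$G'(E)$.
\end{definition}

In $Y$ the cycle $Z[z]$ is compact, while in $X_E(U')$ it runs into the cusps. The
operator $T_\p$ acts on functions on $G'(\A_E)/U'$ by summing over neighbours in
the tree at $\p$. It is self-adjoint, and $Z[T_\p z]=T_\p Z[z]$. By a Hecke operator
we mean a polynomial in the $T_\p$ with integer coefficients.

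For $g\in G(\A_F)$, let $Z(g)$ be the closed geodesic in $Y$ whose weight is the
indicator function of $S(F)gU$. Put
\[
W=\prod_vW_v=S(\A_F)\cap gUg^{-1},\qquad P_g=S(F)\backslash S(\A_F)/W.
\]
The element $j$ inverts $S$ and reverses $L$, so $P_{jg}=P_g$ and
\begin{equation}\label{eq:reverse}
Z(sjg)=-Z(s^{-1}g).
\end{equation}

\begin{lemma}\label{lem:kill}
Let $b$ be a $k$-valued system of eigenvalues that is not automorphic over $E$. Let
$X=X_E(U')$, let $\bar X$ be its Borel--Serre compactification, and let $\Sigma$ be
a finite set of primes outside of which $U'$ is the standard maximal compact
subgroup. Then there is a Hecke operator $t$ away from $\Sigma$, with $b(t)\neq0$,
that annihilates $H^*(X)$, $H_*(X)$, $H_*(\bar X,\partial\bar X)$ and
$H_*(\partial\bar X)$.
\end{lemma}
\begin{proof}
The localisation of $H^*(X,\F_\ell)$ at the maximal ideal $\ker b$ vanishes. By
Nakayama's lemma, Poincar\'e duality, and the exact sequence of the pair, so do the
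localisations of the four modules. They are finitely generated, so the result
follows.
\end{proof}

Let $\T$ be the ring of Hecke operators for $Y$ away from $q\dd\n$, let
$\m\subset\T$ be the annihilator of $\varphi$, and let $M=H_1(Y)$. By multiplicity
one, $M/\m M$ has dimension $1$ over the finite field $k_0=\T/\m\subset k$. Thus
$M_\m$ is cyclic, and we may scale $\varphi$ to take values in $k_0$. Since
$a_\q\neq0$, the operator $T_\q$ is invertible on $M_\m$.

\begin{lemma}\label{lem:charzero}
If $M_\m$ is infinite, then the conclusions of Theorem \ref{thm:criterion} hold.
\end{lemma}
\begin{proof}
In this case the eigenvalues of $\T$ on $\varphi$ are the reductions of those on an
eigenform in $H^1(Y,\bar\Q_\ell)$. By \cite{JL}, that form corresponds to a cuspidal
cohomological representation of $\PGL_2$ over $F$. Its eigenvalue at the inert
prime $\q$ is non-zero, so it is not induced from $K$. By \cite{Langlands}, its base
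change is cuspidal and cohomological. The eigenvalues therefore occur in cohomology
in characteristic $0$, and we reduce them modulo $\ell$.
\end{proof}

\begin{proposition}\label{prop:nonintegral}
Suppose that $M_\m$ is finite. Let $w\colon P_g\to\Z$ be a function such that
$\sum_{s,s'}w(ss')\varphi(Z(sg))\varphi(Z(s'g))\neq0$. Then there exist $h,h'\in\T$
annihilating $H_1(Y,\Q)$, and an integer $N\geq5$, such that for all
$t\in\T\setminus\m$ we have
\[
\sum_{s,s'\in P_g}w(s/s')\,\lk\bigl(t^NhT_\q Z(sg),\,h'Z(s'jg)\bigr)\neq0
\quad\text{in }\Q/\Zl.
\]
\end{proposition}
\begin{proof}
The module $M_\m$ is a direct summand of $M$, and some $h'\in\T$ acts as the
projection onto it. Let $\bar\T$ be the finite local ring through which $\T$ acts on
$M_\m$, and let $\alpha$ be a generator of $M_\m$ with $\varphi(\alpha)=1$. Then
$\varphi(u\alpha)=u\bmod\m$ for $u\in\bar\T$. The linking form is perfect on $M_\m$,
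and $\bar\T$ acts by self-adjoint operators. Hence for $h=h_1h'$ the sum equals
$\lk(t^Nh_1u\alpha,\alpha)$, for an element $u\in\bar\T$ independent of $t$ and
$h_1$. By \eqref{eq:reverse}, the residue of $u$ is $-a_\q$ times the sum in the
hypothesis, so $u$ is a unit. Choose $h_1$ with $\lk(h_1u\alpha,\alpha)\ne0$, and
take $N=5\cdot\#\bar\T^\times$.
\end{proof}

\section{Linking numbers as sums over double cosets}\label{sec:linking}
For $y\in\PGL_2$ put $\xi(y)=y_{12}y_{21}/(y_{11}y_{22})\in\mathbb P^1\setminus\{1\}$
when this is not $0/0$, and call $y$ \emph{regular} if all its entries are non-zero.
On $G$ this invariant becomes $\xi(a+\beta j)=e\N\beta/\N a$. The group
$S'(E)\times S'(E)$ acts freely on the regular elements, and $\xi$ separates the
orbits. For $G$, this follows from Hilbert's Theorem 90, and the values of $\xi$ on
regular elements form the set $e\N K^\times$. For regular $y\in\PGL_2(\C)$, the ratio
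of the endpoints of $yL$ is $\xi(y)$. So $L$ and $yL$ have no common endpoint, and
they are disjoint if $\xi(y)\notin\R$.

\begin{definition}
For a finite place $v$, put $d_v(\xi)=\max(0,\ord_v(1-\xi))$, with
$d_v(\infty)=0$. We call $\xi\in\mathbb P^1(F)\setminus\{1\}$ \emph{separating} if
$d_\q(\xi)$ is odd and $d_v(\xi)$ is even for all other $v\mid q$.
\end{definition}

\begin{lemma}\label{lem:separating}
A separating $\xi$ does not lie in $\R\cup\{\infty\}$.
\end{lemma}
\begin{proof}
Clearly $\xi\neq\infty$. The field $F_0=F\cap\R$ is a proper subfield of $F$, and
$\q$ has degree $1$ and is unramified. So there is a prime $v\neq\q$ above
$\q\cap F_0$. It is also unramified, so $d_v=d_\q$ on $F_0$.
\end{proof}

\begin{notation}
Let $\mu$ be an even real function on $\R$ with $\mu(0)=1$ and with smooth compactly
supported Fourier transform. Let $\delta$ be the current of integration over $L$,
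and let $\Delta$ be the Laplace operator on forms. For $R,\varepsilon>0$, put
\[
\sigma_R=\mu(R\sqrt\Delta)\,\delta,\qquad
\kappa_R=\frac{\mu(R\sqrt\Delta)-\mu(\varepsilon\sqrt\Delta)}{\Delta}\,d^*\delta.
\]
By finite propagation speed \cite{CGT}, these are smooth forms on $\hyp$, supported
within distance $O(R)$, respectively $O(R+\varepsilon)$, of $L$. They are invariant
under the diagonal torus, $\sigma_R$ is a Thom form for $L$, and
$d\kappa_R=\sigma_R-\sigma_\varepsilon$. For regular $y$ with $\xi(y)=\xi$, and for a
function $m$ on $F\setminus\{0,1\}$, put
\[
I_R^\mu(\xi)=\int_Ly_*\kappa_R,\qquad
\cL^\mu(m)=\lim_{R\to\infty}\sum_\xi m(\xi)I_R^\mu(\xi).
\]
Each assertion about $\cL^\mu(m)$ below includes the claims that the sums are finite
and that the limit exists, and holds for all sufficiently small $\varepsilon$.
\end{notation}

We begin with dimension $3$, that is with $Y$, or with $X_F(U')$ for $F$ imaginary
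quadratic. Call two weights $z$, $z'$ \emph{separated} if $\xi(x)$ is defined and
separating whenever $x\in G'(F)$ and $z(g)z'(x^{-1}g')\neq0$ for some $g$, $g'$ that
agree above $q$. This property is preserved by Hecke operators away from $q$. By
Lemma \ref{lem:separating}, the cycles of separated weights are disjoint and have no
cusp in common. Put
\[
m_{z,z'}(\xi(x))=\sum_{g\in G'(\A_F)/U'}z(g)z'(x^{-1}g)
\]
for regular $x$, and extend $m_{z,z'}$ by $0$. Unfolding gives
\begin{equation}\label{eq:unfold}
\int_{Z[z]}\kappa_R[z']=\sum_\xi m_{z,z'}(\xi)I_R^\mu(\xi).
\end{equation}
The sum is finite, because $Z[z]$ meets the support of $\kappa_R[z']$ in a compact
set.

\begin{proposition}\label{prop:compact}
Let $z$, $z'$ be separated weights for $Y$ whose cycles are trivial in $H_1(Y,\Q)$.
Then $\lk(Z[z],Z[z'])=-\cL^\mu(m_{z,z'})$.
\end{proposition}
\begin{proof}
Write $Z[z]=\partial C$ with a rational chain $C$. For small $\varepsilon$, the
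linking number is $\int_C\sigma_\varepsilon[z']$. By Stokes' theorem,
\eqref{eq:unfold} equals $\int_C\sigma_R[z']-\int_C\sigma_\varepsilon[z']$. The form
$\sigma_R[z']$ is the image of the current $Z[z']$ under $\mu(R\sqrt\Delta)$. As
$R\to\infty$ it tends to the harmonic part of that current, which is $0$.
\end{proof}

The last step has the following analogue in the presence of cusps. Write
$\|\omega\|_n=\|(1+\Delta)^n\omega\|_{L^2}$.

\begin{lemma}\label{lem:decay}
Let $X$ and $t$ be as in Lemma \ref{lem:kill}, and let $z$ be a weight. Then for
every $n$ we have $\|\sigma_R^{\boxtimes r}[t^2z]\|_n\to0$ as $R\to\infty$.
\end{lemma}
\begin{proof}
Use upper half-space coordinates $(x_i,y_i)\in\C\times\R_{>0}$ at a cusp, and let
$y=\prod y_i$. The cusp fibres over the product of an $(r-1)$-torus and a ray, via
$(y_i)$. The fibres are tori whose diameter and injectivity radius are of order
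$y^{-1/r}$. For a form $\omega$, let $\omega_0$ be its average over the fibres. By
elliptic regularity, any given number of derivatives of $\omega$ are
$O(y\|\omega\|_n)$ if $n$ is large. Fourier expansion along the fibres then gives
\begin{equation}\label{eq:cusp}
|\omega-\omega_0|\ll y^{-1}\|\omega\|_n
\end{equation}
for some $n$.

High in the cusp, $Z[tz]$ is a combination of flats on which the $x_i$ are constant.
Its pushforward to the base is a multiple of the fundamental class. That multiple
is $0$, because $t$ annihilates $H_*(\partial\bar X)$. The restrictions of
$\omega_0$ to these flats all come from the same form on the base, so their
integrals cancel. Hence \eqref{eq:cusp} gives $|\int_{Z[tz]}\omega|\ll\|\omega\|_n$
for all compactly supported $\omega$. In other words, the current $Z[tz]$ lies in a
Sobolev space of negative order.

The form $\sigma_R^{\boxtimes r}[t^2z]$ is the image of $tZ[tz]$ under
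$\prod_i\mu(R\sqrt{\Delta_i})$, where $\Delta_i$ is the Laplace operator of the $i$-th
factor. By the spectral theorem, it converges in every Sobolev norm to the harmonic
part of $tZ[tz]$. Every square-integrable harmonic form is the sum of a cuspidal
form and a locally invariant form, and the cuspidal ones inject into $H^*(X,\R)$
\cite{Harder}. So the cuspidal ones are annihilated by $t$. The invariant ones have
degree $0$ or $3$ in each factor, while $\Lambda$ has dimension $1$ in each factor.
The harmonic part is therefore $0$.
\end{proof}

\begin{proposition}\label{prop:bianchi}
Let $E=F$ be imaginary quadratic, let $X$ and $t$ be as in Lemma \ref{lem:kill} with
$\Sigma$ containing the primes above $q$, and let $z$, $z'$ be separated weights.
Then $\cL^\mu(m_{z,t^5z'})\in\Zl$.
\end{proposition}
\begin{proof}
By self-adjointness, $m_{z,t^5z'}=m_{t^3z,t^2z'}$. Let $\mathcal C$ be the smallest
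set of cusps that contains the ends of $Z[z]$ and is stable under the Hecke
correspondences away from $\Sigma$. It contains no end of $Z[t^2z']$.

Write $Z[tz]=\partial C_1$, where $C_1$ is a $\Zl$-chain that in each cusp is the
product of a ray and a $1$-chain on the cusp torus. Outside of $\mathcal C$ these
$1$-chains are cycles, so those of $t^2C_1$ are boundaries. Cap them off to obtain a
chain $C$ with $\partial C=Z[t^3z]$ and with all ends in $\mathcal C$. At the cusps
in $\mathcal C$, integration of translation invariant $1$-forms over the $1$-chains
defines an element of $H_1(\partial\bar X,\R)$, compatibly with Hecke operators. For
$C$ this element vanishes. So the averages $\omega_0$ integrate to $0$ over the ends
of $C$, and \eqref{eq:cusp} gives $|\int_C\omega|\ll\|\omega\|_n$.

By Lemma \ref{lem:decay}, we get $\int_C\sigma_R[t^2z']\to0$. The integral
$\int_C\sigma_\varepsilon[t^2z']$ is an intersection number, so lies in $\Zl$. The
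result follows from Stokes' theorem and \eqref{eq:unfold}.
\end{proof}

We now take $E=K$. The complex place of $F$ gives the first two factors of $\hyp^r$,
and each real place gives one more. Let $\cV$ be the $F$-variety of non-degenerate
Hermitian matrices $x=\smat{b}{a}{\bar a}{c}$, which we write as $(a,b,c)$. The group
$\GL_2(K)$ acts by $g\cdot x=gx\bar g^{\mathrm t}$, so that $\tau\in A$ sends
$(a,b,c)$ to $(\tau a,b\N\tau,c)$. Put $\xi(x)=bc/\N a$. The group $A(K)$ acts
freely on the elements of $\cV(F)/F^\times$ with $abc\neq0$, and the
$x_\xi=(1,\xi,1)$ represent the orbits.

Suppose that $x\in\cV(F)$ is indefinite at all real places. We attach to it an
oriented totally geodesic submanifold $\Gamma_x\subset\hyp^r$ of dimension $2r-1$, as
follows. In the first two factors, take the graph $\{(yp,p):p\in\hyp\}$ of the image
$y\in\PGL_2(\C)$ of $x\smat01{-1}0$ under the first embedding of $K$; note that
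$\xi(y)=\xi(x)$. In each other factor, identify $\hyp$ with the positive Hermitian
matrices $p$ modulo scalars, and take the plane $\tr(p^{-1}x)=0$, co-oriented by the
sign of $\tr(p^{-1}x)$. Then $\Gamma_{g\cdot x}=g\Gamma_x$, and for
$\lambda\in F^\times$ we have $\Gamma_{\lambda x}=\eta_\infty(\lambda)\Gamma_x$.

\begin{definition}
A \emph{test function} on $\cV(F_v)$ is a locally constant $\Zl$-valued function
$f'$, compactly supported modulo scalars, with $f'(\lambda x)=\eta_v(\lambda)f'(x)$
for $\lambda\in F_v^\times$. For $v$ unramified in $K$, the \emph{basic} test function
is $1$ on unimodular matrices and is supported on their multiples. A test function
on $\cV(\A_F)$ is a finite sum of products of local ones, almost all of which are
basic.

A function on $\cV(F_v)$, $G(F_v)$ or $\PGL_2(F_v)$ is \emph{odd}, respectively
\emph{even}, if on its support $\xi$ is defined and $d_v(\xi)$ is odd, respectively
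even.
\end{definition}

Scalar matrices act on $\cV$ by norms, so $\PGL_2(\A_K)$ acts on test functions.

\begin{proposition}\label{prop:basechange}
Let $E=K$, and let $X$ and $t$ be as in Lemma \ref{lem:kill} with $\Sigma$
containing the primes above $q$. Let $z$ be a weight supported on $A(\A_K)U'$, and
let $f'$ be a $U'$-invariant test function that is odd at $\q$ and even at all other
$v\mid q$. Put
\[
m'(\xi)=\sum_{g\in\PGL_2(\A_K)/U'}z(g)\,(t^3f')(g^{-1}\cdot x_\xi)
\]
if $\xi$ is negative at all real places, and $m'(\xi)=0$ otherwise. Then
$\cL^{\mu^2}(m')\in\Zl$.
\end{proposition}
\begin{proof}
On $\hyp^r\times\{gU'\}$ consider $\sum_xf'(g^{-1}\cdot x)\Gamma_x$, where $x$ runs
over the elements of $\cV(F)/F^\times$ that are indefinite at all real places. This
defines a cycle $B$ in $X$, which we claim is compact. The determinant of an $x$
that occurs is a local norm outside of a fixed finite set, so these $x$ lie in
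finitely many $\PGL_2(K)$-orbits. For given $x$, the $g$ that occur form a compact
set modulo the ad\`elic points of the stabiliser $\mathrm{PGU}(x)$. Finally,
$-\det x=\N a\,(1-\xi)$ has odd valuation at $\q$ on the support of $f'$. So $x$ is
anisotropic, and $\mathrm{PGU}(x)$ has compact arithmetic quotients. This proves
the claim.

Thus $tB=\partial C$ for a compact $\Zl$-chain $C$. Whenever
$(t^2z)(g)\,(tf')(g^{-1}\cdot x)\neq0$, the invariant $\xi(x)$ is separating. So $tB$
is disjoint from $Z[t^2z]$, and $\int_C\sigma_\varepsilon^{\boxtimes r}[t^2z]$ is an
intersection number, which lies in $\Zl$. By Lemma \ref{lem:decay}, we have
$\int_C\sigma_R^{\boxtimes r}[t^2z]\to0$. Now
$\sigma_R^{\boxtimes r}-\sigma_\varepsilon^{\boxtimes r}=d\kappa'$, where
\[
\kappa'=\sum_{i=1}^r\sigma_\varepsilon^{\boxtimes(i-1)}\boxtimes\kappa_R\boxtimes
\sigma_R^{\boxtimes(r-i)}.
\]
By Stokes' theorem, unfolding, and the self-adjointness of $t$, the difference of the
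two integrals over $C$ is the finite sum
\[
\sum_\xi\Bigl(\sum_gz(g)(t^3f')(g^{-1}\cdot x_\xi)\Bigr)\int_{\Gamma_{x_\xi}}\kappa',
\]
taken over those $\xi$ that are less than $1$ at all real places.

It remains to compute the last integral. The terms of $\kappa'$ with $i>2$ vanish on
the $3$-dimensional graph, having degree $4$ there. In the other two terms, each real
place contributes the intersection number of $L$ with the plane. The point
$\diag(u,1)$ of $L$ lies on the plane if and only if $\xi/u+1=0$. So this number is a
fixed sign if $\xi<0$, and is $0$ otherwise. The first two factors contribute
\[
\int_\hyp\bigl(\kappa_R\wedge y_*\sigma_R+\sigma_\varepsilon\wedge y_*\kappa_R\bigr)
=\int_L\frac{\mu(R\sqrt\Delta)^2-\mu(\varepsilon\sqrt\Delta)^2}{\Delta}\,d^*y_*\delta
=I_R^{\mu^2}(\xi).
\]
Here we have moved all operators to one side, using that functions of $\Delta$ are
symmetric and that $\int d^*\omega\wedge\omega'=\int\omega\wedge d^*\omega'$ for
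$2$-forms on $\hyp$. This is justified, because bounded neighbourhoods of $L$ and
$yL$ have compact intersection.
\end{proof}

\section{Some orbital sum calculations}\label{sec:orbital}
This section contains integral versions of the local results of
\cite{Jacquet1,Jacquet2}. Fix a finite place $v$ and a compact open subgroup $W_v$
of $S(F_v)$, with preimage $\tilde W_v\subset K_v^\times$. If $K_v$ is a field, let
$W'_v$ be the group of units in $\tilde W_v$, and let $W''_v$ be the kernel of
$\eta_v$ on the units of $F_v$. If $K_v=F_v\times F_v$, identify $S(F_v)$ with
$F_v^\times$ by $(a_1,a_2)\mapsto a_1/a_2$, and put $W'_v=W_v\times W_v$ and
$W''_v=W_v$.

Let $f$ and $f''$ be locally constant compactly supported functions on $G(F_v)$ and
on $\PGL_2(F_v)$, bi-invariant under $W_v$ and $W''_v$ respectively. Let $f'$ be a
$W'_v$-invariant test function. For $a\in K_v^\times$, for $n\neq0,\N a$, and for
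$\xi\neq0,1$, put
\begin{align*}
O_f(a,n)&=\sum_{u\in S(F_v)/W_v}f\bigl(u^{-1}(a+\beta j)u\bigr)
\qquad\text{if }n=e\N\beta,\\
O'_{f'}(a,n)&=\sum_{\tau\in\tilde W_v/W'_v}f'(\tau a,n\N\tau,1),\\
O''_{f''}(\xi)&=\sum_{u,u'\in F_v^\times/W''_v}\eta_v(u')\,
f''\bigl(u^{-1}\smat1\xi11u'\bigr).
\end{align*}
Put $O_f(a,n)=0$ if $n\notin e\N K_v^\times$, and
$O_f(\xi)=\sum_{a\in S(F_v)/W_v}O_f(a,\xi\N a)$. We say that $f'$ \emph{matches} $f$
if $O'_{f'}(a,n)=O_f(a,n)$ for all $a$ and $n$, and that $f''$ \emph{matches} $f$ if
$O''_{f''}(\xi)=O_f(\xi)$ for all $\xi$.

\begin{lemma}\label{lem:transfer}
Every $\Z$-valued $f$ is matched by $\Z[\frac12]$-valued functions $f'$ and $f''$. If
$K_v$ is a field and $f$ is odd or even, then $f'$ and $f''$ can be taken to have the
same parity.
\end{lemma}
\begin{proof}
If $v$ is split, identify $a+\beta j$ with $\smat{a_1}{e\beta_1}{\beta_2}{a_2}$. Then
$f''=f$ and $f'(a,b,c)=f\smat{a_1}bc{a_2}$ match $f$ term by term.

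Suppose that $K_v$ is a field, so that $S(F_v)$ is compact. If $\beta/a$ is small,
then $O_f(a,e\N\beta)=(S(F_v):W_v)f(a)$. Hence
\[
O_f(a,n)=\tfrac12\bigl(1+\eta_v(en)\bigr)H(a,n),
\]
where $H$ is a locally constant $\Z$-valued function on $\{\N a\neq n\}$ that agrees
with $O_f$ unless $n/\N a$ is small. It is invariant under
$(a,n)\mapsto(\tau a,n\N\tau)$ for $\tau\in\tilde W_v$, and is compactly supported
modulo this action. Let $\rho>1$ generate the group $|\N\tilde W_v|$, and let
$\cD=\{(a,n):1\leq\max(|\N a|,|n|)<\rho\}$. Put
\[
f'(a,b,c)=\tfrac12H(a,bc)\bigl(\eta_v(c)\one_\cD(a/c,b/c)+\eta_v(eb)\one_\cD(a/b,c/b)\bigr),
\]
where a term with a vanishing denominator is $0$. This is a $W'_v$-invariant test
function. Each of the two indicator functions picks out exactly one class $\tau$ in
the sum $O'_{f'}(a,n)$, so $f'$ matches $f$.

In the same way, $O_f(\xi)=\frac12(1+\eta_v(e\xi))H(\xi)$, where $H$ is locally
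constant and compactly supported on $\mathbb P^1(F_v)\setminus\{1\}$, and agrees with
$O_f$ outside of small neighbourhoods of $0$ and $\infty$. Let $\cD_i$ be the set of
$y\in\PGL_2(F_v)$ in which both entries of the $i$-th row have the same absolute
value as the largest entry of the other row. Let $\iota\leq2$ be the index of $W''_v$
in the units, and put
\[
f''(y)=\frac{H(\xi(y))}{2\iota^2}\bigl(\eta_v(y_{21}/y_{22})\one_{\cD_2}(y)
+\eta_v(ey_{12}/y_{11})\one_{\cD_1}(y)\bigr).
\]
Each indicator function picks out $\iota^2$ terms of $O''_{f''}(\xi)$, so $f''$
matches $f$. The claim about parities is clear from the formulae, since $d_v=0$ near
$0$ and $\infty$.
\end{proof}

Call $v$ \emph{good} if it is odd and unramified in $K$, if $e$ is a unit, if
$\cO_v=\Z_{K,v}\oplus\Z_{K,v}j$, and if $W_v=S(F_v)\cap U_v$. Let $\mathrm{bc}$ be
the homomorphism of Hecke algebras that sends $T_\PP$ to $T_v$ if $v$ is split, and
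to $T_v^2-2\N v$ if $v$ is inert.

\begin{lemma}\label{lem:fundamental}
Let $v$ be good, let $f'_0$ be the basic test function, and let $f''_0$ be the
indicator function of $\PGL_2(\Z_{F,v})$.
\begin{enumerate}
\item For every Hecke operator $t$ at the primes of $K$ above $v$, the function
$tf'_0$ matches $\mathrm{bc}(t)\one_{U_v}$.
\item For every Hecke operator $t$ at $v$, the function $tf''_0$ matches
$t\one_{U_v}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For split $v$ both claims follow from the identifications in the previous proof.
Let $v$ be inert, with uniformiser $\varpi$ and norm $p$. Write $o=\ord_v\xi$ and
$d=d_v(\xi)$. Let $f_m$ be the indicator function of the elements of $G(F_v)$ that
move the base vertex of the tree by $m$. An element with invariant $\xi$ moves it by
$d$, and $W_v=S(F_v)$. So $O_{f_m}(\xi)=O_{f_m}(1,\xi)$ is $1$ if $o$ is even and
$d=m$, and is $0$ otherwise.

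(1) It suffices to take $a=1$. For even $m$, let $f'_m$ be the test function that is
$1$ on primitive integral matrices whose determinant has valuation $m$, and that is
supported on their multiples. Put $n(i)=\min(0,i+o,-i)$. Then
\[
O'_{f'_m}(1,\xi)=\sum_{i\in\Z}(-1)^if'_m(1,\varpi^i\xi,\varpi^{-i})
=\sum_{i:\ \ord_v(1-\xi)-2n(i)=m}(-1)^{i+n(i)}.
\]
If $o$ is odd, then the terms cancel under $i\mapsto-o-i$. If $o$ is even, then the
sum is $1$ if $m=d$, it consists of two terms equal to $1$ if $m-d$ is positive and
even, and it is empty otherwise. Thus $f'_m$ matches
$f_m+2(f_{m-2}+f_{m-4}+\dots+f_0)$.

A unimodular form has $p+1$ isotropic lines modulo $\varpi$. On the corresponding
sublattices it is $\varpi$ times a unimodular form, and on the other $p^2-p$
sublattices of index $p^2$ it is primitive. A primitive form with $m\geq2$ is
$\varpi^2$ times a primitive form on one sublattice of index $p^2$, and is primitive
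on the other $p^2$. Hence
\begin{gather*}
T_\PP f'_0=f'_2-(p+1)f'_0,\qquad T_\PP f'_2=f'_4+(p^2-p)f'_0,\\
T_\PP f'_m=f'_{m+2}+p^2f'_{m-2}\quad(m\geq4).
\end{gather*}
On the other hand, $T_v^2-2p$ sends $f_0$ to $f_2+(1-p)f_0$, sends $f_2$ to
$f_4+(p^2+p)f_0$, and sends $f_m$ to $f_{m+2}+p^2f_{m-2}$ for $m\geq4$. So the
functions $f_m+2(f_{m-2}+\dots+f_0)$ satisfy the same recursion under
$\mathrm{bc}(T_\PP)$ as the $f'_m$ do under $T_\PP$.

(2) Let $f''_m$ be the analogue of $f_m$ on $\PGL_2(F_v)$. The vertex defined by
$\smat1\xi11\diag(\varpi^i,1)$ has distance $d+\delta_i$ from the standard
apartment, where $\delta_i$ is the distance from $i$ to the interval with endpoints
$0$ and $o$. Therefore
\[
\sum_{m\geq0}O''_{f''_m}(\xi)X^m=\frac{1+X}{1-X}\sum_{i\in\Z}(-1)^iX^{d+\delta_i}.
\]
This is $0$ if $o$ is odd and $X^d$ if $o$ is even, so $f''_m$ matches $f_m$.
\end{proof}

\section{Transfer of torsion classes}\label{sec:transfer}

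\begin{proof}[Proof of Theorem \ref{thm:criterion}]
By Lemma \ref{lem:charzero}, we may assume that $M_\m$ is finite. In case (1), let
$w$ be the indicator function of an element of $P_g$ at which $\theta_g^2$ has a
non-zero coefficient. In case (2), let $w=\chi$, with values in $\{\pm1\}$. Let $h$,
$h'$ and $N$ be as in Proposition \ref{prop:nonintegral}, and put
\[
\Phi=hT_\q\one_{gU},\qquad\Phi'=h'\one_{jgU},\qquad
f(y)=\sum_{x\in G(\A_F)/U}\Phi(x)\Phi'(y^{-1}x).
\]
The function $f$ is a finite sum of products of $\Z$-valued bi-$W_v$-invariant
functions $f_v$. Choose a finite set $\Sigma$, containing the primes dividing $q\dd\n$
and in case (2) those at which $\nu$ ramifies, such that every $v\notin\Sigma$ is good
and has $\Phi_v=\Phi'_v=f_v=\one_{U_v}$.

At $v\mid q$, the algebra $D$ is split and $K$ is inert. So $\ord_ve$ is even, and
$d_v(\xi(y))\equiv\ord_v\nrd y\pmod2$ for all $y\in G(F_v)$. It follows that $f$ is
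odd at $\q$ and even at the other $v\mid q$.

For $s\in P_g$ put $z_s(x)=\sum_u\Phi(u^{-1}x)$, the sum running over the
$u\in S(\A_F)/W$ that map to $s$, and define $z'_s$ in the same way from $\Phi'$. These
are separated weights, with cycles $hT_\q Z(sg)$ and $h'Z(sjg)$. For a Hecke operator
$t$ away from $\Sigma$, put $m_t=\sum_{s,s'}w(s/s')m_{tz_s,z'_{s'}}$. Propositions
\ref{prop:nonintegral} and \ref{prop:compact} show that for every $\mu$,
\begin{equation}\label{eq:nonintegral}
\cL^\mu(m_{t^N})\notin\Zl\qquad\text{if }t\notin\m.
\end{equation}
If $x=1+\beta j$ has invariant $\xi$, then substituting $a=u'/u$ gives
\begin{equation}\label{eq:global}
m_t(\xi)=\sum_{u,u'\in S(\A_F)/W}w(u/u')\,(tf)(u^{-1}xu')
=\sum_{a\in S(\A_F)/W}w(a^{-1})\,O_{tf}(a,\xi\N a).
\end{equation}
Here global orbital sums are products of local ones, extended linearly. If $\xi$ is
negative at all real places and does not lie in $e\N K^\times$, then by Hasse's norm
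theorem $\xi/e$ fails to be a norm at some finite place. So the outer terms of
\eqref{eq:global} both vanish for such $\xi$.

(1) By Lemma \ref{lem:transfer}, there is a test function $f'$ that matches $f$ at the
places in $\Sigma$, has the same parities above $q$, and is basic outside of $\Sigma$.
For $v\in\Sigma$, let $U'_v$ be the product of $W'_v$ and a principal congruence
subgroup, so small that $U'_v$ fixes $f'$ and meets $A(K_v)$ in $W'_v$. Take $U'_v$
standard for $v\notin\Sigma$. Let $z$ be the weight supported on $A(\A_K)U'$ with
$z(\tau U')=w(\tau)$.

Suppose that the base change of $\varphi$ is not automorphic over $K$, and let $t$ be
as in Lemma \ref{lem:kill}, so that $\mathrm{bc}(t)\notin\m$. Apply Proposition
\ref{prop:basechange} to $z$ and $t^{N-3}f'$. If $\xi$ is negative at all real
places, then
\[
m'(\xi)=\sum_{a\in\A_K^\times/W'}w(a^{-1})\,(t^Nf')(a,\xi\N a,1)
=\sum_{a\in S(\A_F)/W}w(a^{-1})\,O'_{t^Nf'}(a,\xi\N a).
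\]
By Lemma \ref{lem:fundamental}(1) and \eqref{eq:global}, we have
$m'=m_{\mathrm{bc}(t)^N}$. Hence $\cL^{\mu^2}(m_{\mathrm{bc}(t)^N})\in\Zl$, which
contradicts \eqref{eq:nonintegral}.

(2) Put $f_\nu=f\cdot(\nu\circ\nrd)$. It is bi-$W$-invariant, since $\chi$ is trivial
on $W$. Let $t\mapsto t_\nu$ be the automorphism of the Hecke algebra away from
$\Sigma$ given by $T_\p\mapsto\nu(\p)T_\p$. Since $\nu$ is trivial on $F^\times$,
equation \eqref{eq:global} gives $m_{t_\nu}(\xi)=O_{tf_\nu}(\xi)$.

Choose $f''$ matching $f_\nu$, with the same parities above $q$, and equal to $f''_0$
outside of $\Sigma$. As before, choose a level $U''$ under which $f''$ is
bi-invariant and which meets $A(\A_F)$ in $W''$. Let $z$ be the indicator function of
$A(\A_F)U''$, and put
\[
z'(x)=\sum_{u\in\A_F^\times/W''}\eta(u)f''(x^{-1}u).
\]
These are separated weights. By Lemma \ref{lem:fundamental}(2), we have
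$m_{z,tz'}=O''_{tf''}=m_{t_\nu}$ for all $t$ away from $\Sigma$.

Suppose that $(a_\p)$ is not automorphic over $F$. Then neither is its twist
$(\nu(\p)a_\p)$. Let $t$ be as in Lemma \ref{lem:kill} for the twist, so that
$t_\nu\notin\m$. Proposition \ref{prop:bianchi}, applied to $z$ and $t^{N-5}z'$, gives
$\cL^\mu(m_{t_\nu^N})\in\Zl$, which contradicts \eqref{eq:nonintegral}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:galois}]
Let $E$ be $F$ or $K$, respectively. If $K$ is a CM field, then $F$ is imaginary
quadratic, so in both cases $E$ is a CM field containing an imaginary quadratic
field. For such $E$, Scholze \cite[\S V.4]{Scholze} attaches a representation as in
the corollary to every system of eigenvalues with trivial central character in the
mod $\ell$ cohomology of a congruence quotient for $\GL_2$ over $E$. At suitable
levels, these quotients are principal bundles over those for $\PGL_2$ with compact
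abelian fibre. The Leray spectral sequence, in the lowest degree in which our
system occurs for $\PGL_2$, shows that it also occurs for $\GL_2$.
\end{proof}

\section{Non-vanishing of periods}\label{sec:periods}
Let $\varphi$ have multiplicity one and take values in $k_0$, and let $\q$ be
admissible. Closed geodesics generate $H_1(Y)$, so $\theta_g\neq0$ for some $K$ and
$g$. However, $\theta_g^2$ may vanish when $\ell$ divides $\#P_g$. We get around this
by choosing first the field and then the conductor.

\subsection{The choice of $K$}
We regard $\varphi$ as a $G(F)$-equivariant family of homomorphisms
$\varphi_g\colon G(F)\cap gUg^{-1}\to k_0$. Let $\cO_g=D\cap g\hat\cO g^{-1}$, and
let $\cO_g^1$ be its group of elements of reduced norm $1$.

\begin{lemma}\label{lem:noncongruence}
There exist $g$, $g'$ that agree away from $\q$ and have distance $2$ in the tree at
$\q$, such that $\psi=\varphi_g-\varphi_{g'}$ is non-zero on every congruence
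subgroup of $\cO_g^1\cap\cO_{g'}^1$.
\end{lemma}
\begin{proof}
Otherwise, $T_\q^2\varphi$ and $(q+1)^2\varphi$ agree on congruence subgroups. Since
$a_\q^2\neq(q+1)^2$, each $\varphi_g$ then vanishes on a congruence subgroup of
$\cO_g^1$. By strong approximation, its restriction to $\cO_g^1$ factors through
$\prod_v\cO_{g,v}^1$. It is trivial on the perfect factor $\SL_2(\Z_q)$, so it extends
to a homomorphism on the group of elements of norm $1$ that are integral away from
$\q$. That group is transitive on the vertices at even distance from $g$, so
$\varphi_g=\varphi_{g'}$ on all of $\cO_g^1\cap\cO_{g'}^1$. Comparing $T_\q^2\varphi$
with $(q+1)^2\varphi$ again, we see that the restriction of $\varphi_g$ to $\cO_g^1$
factors through $\SL_2(\Z/q^2\Z)$, and so is trivial. The image of $\cO_g^1$ in
$G(F)\cap gUg^{-1}$ is normal of $2$-power index. Hence $\varphi=0$, a contradiction.
\end{proof}

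The ring $k[P_g]$ is a product of local rings, indexed by the characters
$P_g\to k^\times$. The \emph{support} of $\theta_g$ is the set of characters at which
its component is non-zero.

\begin{proposition}\label{prop:field}
There are infinitely many quadratic extensions $K\subset D$ of $F$, up to isomorphism,
in which all primes above $q$ are inert, and for which some $g$ has the following
properties:
\begin{enumerate}
\item for every $v$, the group $S(F_v)/W_v$ has no element of order $\ell$;
\item there are $\chi_1$, $\chi_2$ in the support of $\theta_g$, and
$u_0\in S(F_\q)$, such that $\chi_2(u_0)\neq\chi_1(u_0)^{\pm1}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $g$, $g'$, $\psi$ be as in Lemma \ref{lem:noncongruence}, and let
$\Gamma=\cO_g^1$. Choose $n\geq2$ with $q^{n-1}\nmid(\#k_0)^2-1$, a vertex $o$ of the
tree at $\q$ at distance $n$ from both $g$ and $g'$, and an arbitrarily large prime
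$v_0$. We look for $\gamma\in\Gamma$ with $\psi(\gamma)\neq0$ that satisfies the
following local conditions.
\begin{itemize}
\item At $\q$, the element $(\gamma-1)/q^n$ lies in the maximal order of $o$, and its
characteristic polynomial is irreducible modulo $\q$.
\item At the other $v\mid q$, the characteristic polynomial of $\gamma$ is irreducible
modulo $v$.
\item At every $v\nmid q\dd$ with $\N v>3$ we have $\ord_v((\tr\gamma)^2-4)\leq1$,
with equality at $v_0$.
\end{itemize}
Each defines a non-empty compact open subset of $\cO_{g,v}^1$; for $v\mid2\n$ use a
diagonal matrix. The complement of that subset has measure $O(\N v^{-2})$.

We count $\gamma\in\Gamma\subset\SL_2(\C)$ with $\|\gamma\|\leq X$. Their number in a
coset of a subgroup of finite index $i$ is asymptotic to $cX^4/i$. For principal
congruence subgroups the error is $O(X^{4-\delta})$, with $\delta>0$ and the implied
constant independent of the level and of the coset. This is the lattice point
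theorem of \cite{GN}, the uniform spectral gap being provided by \cite{JL,GJ}. By
Lemma \ref{lem:noncongruence}, $\psi$ is non-zero on at least half of every
congruence class in its domain. So for every $B$, the $\gamma$ with
$\psi(\gamma)\neq0$ that satisfy the conditions at all $v$ with $\N v\leq B$ have
density at least $c'>0$, where $c'$ is independent of $B$. The number of $\gamma$ that
fail at some $v$ with $B<\N v\leq X^{\delta/6}$ is $O(X^4/B+X^{4-\delta/6})$.

Now suppose that $\gamma\neq\pm1$ fails at a larger $v$. Then $\tr\gamma\pm2$ is a
non-zero element of $v^2$ that is bounded at the real places and is $O(X)$ at the
complex place. This leaves $O(X^2/\N v^2)$ traces. Each trace occurs
$O(X^{2+\epsilon})$ times. Indeed, write $\gamma=a+\beta j_0$ with respect to a fixed
quadratic subfield of $D$, so that $a$ and $\beta$ have bounded denominators. There
are $O(X^2)$ choices of $a$ with given trace, and $a$ determines $\N\beta$. The divisor
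bound then leaves $O(X^\epsilon)$ choices of $\beta$. So the larger $v$ exclude
$o(X^4)$ elements in all. For large $B$ and $X$, the required $\gamma$ therefore
exists.

Put $K=F(\gamma)$. It is inert above $q$ and ramified at $v_0$, so we obtain
infinitely many fields. If $v\mid\dd$, or if $v\neq\q$ and $\N v>3$, then
$\cO_{g,v}$ contains the maximal order of $K_v$, so $S(F_v)/W_v$ is infinite cyclic
or has order at most $2$. If $\N v\leq3$, then its torsion subgroup has order
divisible only by $2$ and $3$. At $\q$, it is cyclic of order $(q+1)q^{n-1}$, and acts
simply transitively on the vertices at distance $n$ from $o$. This proves (1).

We have $g'U=ugU$ for some $u\in S(F_\q)/W_\q$ of order $q$. The values
$\varphi_g(\gamma)$ and $\varphi_{g'}(\gamma)$ are the same integer multiple of
$\varphi(Z(g))$ and $\varphi(Z(ug))$, respectively. Hence $[u]\theta_g\neq\theta_g$.
Since $q\neq\ell$, some $\chi_1$ in the support has $\chi_1(u)\neq1$. If $u_0$ has
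order $q^{n-1}$ in $S(F_\q)/W_\q$, then so does $\chi_1(u_0)$. As $\theta_g$ has
coefficients in $k_0$, the character $\chi_2=\chi_1^{\#k_0}$ also lies in the support,
and (2) holds by the choice of $n$.
\end{proof}

\subsection{The choice of the conductor}

\begin{lemma}\label{lem:frobenius}
Let $P'\to P$ be a homomorphism of finite abelian groups that is trivial on
$P'[\ell]$. If $\theta\in k[P']$ has non-zero image in $k[P]$, then $\theta^2\neq0$.
\end{lemma}
\begin{proof}
Write $\theta=\sum c_s[s]$. The sum of the $c_s$ over some coset of $P'[\ell]$ is
non-zero. Its $\ell$-th power is a coefficient of $\theta^\ell=\sum c_s^\ell[s^\ell]$,
so $\theta^\ell\neq0$.
\end{proof}

\begin{proposition}\label{prop:conductor}
Let $K$ be as in Proposition \ref{prop:field}. Then $\theta_{g^*}^2\neq0$ for some
$g^*\in G(\A_F)$.
\end{proposition}
\begin{proof}
Let $g$, $\chi_1$, $\chi_2$, $u_0$ be as in Proposition \ref{prop:field}, and put
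\[
\Sel=\bigl(S(F)\cap S(\A_F)^\ell W\bigr)/S(F)^\ell.
\]
The map $x\mapsto x/\bar x$ embeds $\Sel$ into $K^\times/K^{\times\ell}$. Its image
consists of classes all of whose valuations are divisible by $\ell$, so it is finite.
Let $K_1=K(\zeta_\ell)$. By Kummer theory, adjoining the $\ell$-th roots of these
classes to $K_1$ gives an extension with Galois group $V=\Hom(\Sel,\mu_\ell)$.

The characters $\chi_1$ and $\chi_2$ cut out an abelian extension $H/K$ of degree
prime to $\ell$. The element $u_0$ is represented by a unit of $K_\q$, and $K_1/K$ is
unramified at $\q$, so $u_0$ defines an element of $\Gal(HK_1/K_1)$. By the
Chebotarev Density Theorem, for each $\lambda\in V$ there is a prime $\PP_\lambda$ of
$K$, above a split prime $\p_\lambda$ of $F$, that splits in $K_1$ and has Frobenius
element $(\lambda,u_0)$. We take the $\p_\lambda$ distinct, and so large that they do
not divide $\ell q\dd\n$ and that $g$ lies on the apartment of $S$ at $\p_\lambda$.

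Let $V_i$ be the set of $\lambda$ with $a_{\p_\lambda}\neq\chi_i(u_0)+\chi_i(u_0)^{-1}$.
The right hand sides for $i=1$ and $2$ differ, so $V=V_1\cup V_2$. A vector space is
not the union of two proper subspaces, so some $V_i$ spans $V$. Let $Q$ be the
corresponding set of primes $\p_\lambda$. An element of $\Sel$ that is an $\ell$-th
power at all $\p\in Q$ is then trivial.

Obtain $g^*$ from $g$ by moving, at each $\p\in Q$, to a neighbour off the apartment.
This replaces $W_\p$ by the group of principal units. The neighbours of $g$ at $\p$
are its two translates along the apartment and one $W_\p$-orbit. So the image of
$\theta_{g^*}$ in $k[P_g]$ is
\[
\theta_g\cdot\prod_{\lambda\in V_i}
\bigl(a_{\p_\lambda}-[\PP_\lambda]-[\PP_\lambda]^{-1}\bigr).
\]
Each factor of the product is a unit in the local ring of $\chi_i$, so this image is
non-zero.

Let $s\in S(\A_F)$ represent an element of $P_{g^*}[\ell]$. Then $s^\ell=xu$, where
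$x\in S(F)$, and where $u\in W$ is a principal unit at all $\p\in Q$. Thus $x$ defines
an element of $\Sel$ that is an $\ell$-th power at all $\p\in Q$, so $x=y^\ell$ with
$y\in S(F)$. Now $(s/y)^\ell\in W$, and Proposition \ref{prop:field}(1) gives
$s/y\in W$. So $P_{g^*}[\ell]$ maps trivially to $P_g$, and Lemma
\ref{lem:frobenius} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
At most one of the fields of Proposition \ref{prop:field} is contained in
$F(\zeta_\ell)$. By Proposition \ref{prop:conductor}, Theorem \ref{thm:criterion}(1)
applies to all the others.
\end{proof}

\end{document}
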